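\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
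\newcommand{\bc}{\mathbf{c}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\title[Systems of quadratic forms over function fields]{Systems of quadratic forms over function fields beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for every non-singular system of $R$ quadratic forms in $n\geq 3R+2$ variables over a global function field of odd characteristic, provided that the constant field is large in terms of $n$. For $R\geq 2$ this passes the square-root barrier $n>4R$, and for every $R$ the number of variables is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

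Systems of quadratic equations are a classical testing ground for the circle method. Let $K$ be a global field of characteristic different from $2$. Let $\bQ=(Q_1,\dots,Q_R)$ be a system of quadratic forms in $n$ variables over $K$, and let $\bB$ be the symmetric bilinear map with $\bB(\x,\x)=\bQ(\x)$. Given $\bN\in K^R$, one would like to count the solutions of
$$
\bQ(\x)=\bN,
$$
with $n$ as small as possible in terms of $R$. We impose the usual geometric hypothesis.

\begin{definition}
The system $\bQ$ is \emph{non-singular} if the linear map $\bB(\x,\cdot)$ has rank $R$ at every non-zero solution of $\bQ(\x)=\0$ over an algebraic closure of the ground field. In other words, $\bQ=\0$ cuts out a smooth complete intersection $X\subset\PP^{n-1}$ of codimension $R$.
\end{definition}

For non-singular systems over $\QQ$, Birch \cite{birch} obtained the expected asymptotic formula when $n\geq 2R^2+3R$, and Rydin Myerson \cite{myerson} when $n\geq 9R$. Browning, Pierce and Schindler \cite{BPS} showed that, if $R\mid n$, the system can be encoded by one \emph{generalised quadratic form} over a Galois extension of degree $R$. They treated a special class of such forms, and proposed this point of view as a way to understand arbitrary smooth intersections of quadrics. Very recently, Kim and Yeon \cite{KY} have reached $n\geq 4R+1$ by means of homogeneous dynamics.

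The condition $n>4R$ is the \emph{square-root barrier}. An exponential sum over a box of side $P$ typically has size $P^{n/2}$, while the main term has order $P^{n-2R}$. For $n\leq 4R$ one therefore needs cancellation between different minor arcs. The same difficulty is present over $\FF_q(t)$. Here Lee \cite{lee} has proved the analogue of Birch's theorem, Browning, Vishe and Yamagishi \cite{BVY} have handled systems with constant coefficients for $n>17R$, and Vishe \cite{vishe} has handled pairs of quadrics for $n\geq 9$.

In this paper we shall cross the barrier, and locate the true threshold, over function fields. (The argument relies on \'etale cohomology. It requires a large constant field, and it proves nothing new over number fields.) From now on $K$ is the function field of a smooth, projective, geometrically connected curve $C$ of genus $g$ over $\FF_q$, with $q$ odd. At a place $v$ we have the completion $K_v$, its ring of integers $\cO_v$, a uniformiser $\pi_v$ and a residue field of order $q_v$. We give $\cO_v$ measure $1$.

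Let $W=\prod_v W_v$ be a weight function on the adelic points of affine $n$-space. By this we mean that each $W_v:K_v^n\to\mathbb{C}$ is locally constant and compactly supported, and is the indicator function of $\cO_v^n$ for almost all $v$. For an id\`ele $P$ of norm $|P|\geq 1$, we consider
$$
N_W(\bQ,\bN;P)=\sum_{\substack{\x\in K^n\\ \bQ(\x)=\bN}}W(\x/P).
$$
This includes, for example, the number of solutions in polynomials of degree at most $e$ over $\FF_q$, subject to any fixed congruence conditions. The local densities are
$$
\sigma_v(\bt)=\lim_{j\to\infty}q_v^{Rj}\int_{\ord_v(\bQ(\x)-\bt)\geq j}W_v(\x)\,\mathrm{d}\x,\quad\text{for $\bt\in K_v^R$}.
$$
The following is our main result.

\begin{theorem}\label{t:main}
Let $\bQ$ be a non-singular system of $R$ quadratic forms over $K$ in
$$
n\geq 3R+2
$$
variables. Assume that $q\geq 17^{27n^3}$ and put $\Delta=1/(90R(R+2))$. Then
$$
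N_W(\bQ,\bN;P)=q^{(1-g)(n-R)}|P|^{n-2R}\prod_v\sigma_v(\bN/P_v^2)+O(|P|^{n-2R-\Delta}),
$$
for any $\bN\in K^R$. The local densities exist and their product converges absolutely. The implied constant depends only on $K$, $\bQ$ and $W$.
\end{theorem}

We have not tried to optimise $\Delta$ or the lower bound for $q$. Note that the latter does not depend on the characteristic, the genus or the coefficients of $\bQ$.

\subsection{Homogeneous setting}

The case $\bN=\0$ gives the Manin--Peyre formula for $X$, in the function field form discussed by Peyre \cite{peyre}. We use the height $\prod_v\max_i|x_i|_v$ on $\PP^{n-1}(K)$, and we write $h_K$ for the class number of $K$.

\begin{corollary}\label{c:hom}
Under the hypotheses of Theorem \ref{t:main}, the variety $X$ satisfies the Hasse principle and weak approximation. The number of points of $X(K)$ of height $q^e$ is
$$
\frac{h_K\,q^{(1-g)(n-R)}}{(q-1)\zeta_K(n-2R)}\Big(\prod_v\sigma_v(\0)\Big)q^{(n-2R)e}+O(q^{(n-2R-\Delta)e}),
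$$
where $\sigma_v$ is formed with the indicator function of $\cO_v^n$.
\end{corollary}

For $n>4R$ the existence of a rational point follows from the Lang--Nagata theorem. For $R=2$ the Hasse principle and weak approximation are known when $n\geq 6$, by work of Tian \cite{tian}.

A generalised quadratic form in $s$ variables over a Galois extension of $K$ of degree $d\geq 2$ descends to $d$ quadratic forms in $ds$ variables over $K$, as in \cite[\S 2]{BPS}. Since $4d\geq 3d+2$, our work covers all such forms in $s\geq 4$ variables whose descended system is non-singular, once $q$ is large in terms of $ds$. Over $\QQ$ the corresponding range in \cite{KY} is $s\geq 5$.

Our next result shows that the number of variables cannot be reduced.

\begin{theorem}\label{t:sharp}
Let $2R<n\leq 3R+1$. For any odd $q$ and any $K$, there exist a non-singular system $\bQ$ and a weight $W$ for which the conclusion of Theorem \ref{t:main} fails with $\bN=\0$, even if the error term is weakened to $o(|P|^{n-2R})$.
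\end{theorem}

\subsection{Inhomogeneous setting}

The error term in Theorem \ref{t:main} is uniform in $\bN$, which may therefore grow like $P^2$. Thus the theorem counts the representations of each individual tuple by the system. For fixed $\bN$ we obtain an integral Hasse principle with strong approximation.

\begin{corollary}\label{c:inhom}
Under the hypotheses of Theorem \ref{t:main}, let $\bN\in K^R$ and let $v_0$ be a place with $X(K_{v_0})\neq\emptyset$. For each $v\neq v_0$, let $\Omega_v\subset K_v^n$ be a compact open set containing a non-singular solution of $\bQ(\x)=\bN$, with $\Omega_v=\cO_v^n$ for almost all $v$. Then infinitely many solutions $\x\in K^n$ lie in all the sets $\Omega_v$.
\end{corollary}

\subsection{A few words about the method}

Over a function field the circle method involves a finite sum
$$
\sum_{\alpha\in A}\sum_{\x\in V}\psi\big(\alpha(\bQ(\x)-\bN)\big),
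$$
where $A$ and $V$ are vector spaces over $\FF_q$ of growing dimension. Pugin \cite{pugin}, Sawin \cite{sawin} and Hase-Liu \cite{HL} estimate inner sums of this kind through the singular locus attached to each $\alpha$. We shall instead regard the whole minor arc contribution as one exponential sum in $(\alpha,\x)$. Proposition~\ref{p:coh} bounds it in terms of the critical locus of the phase. This is a variant of the Hooley--Katz estimate \cite{hooley}, in which both the major arcs and a small set of solutions may be discarded.

It then remains to show that few solutions have an unbalanced tangent bundle. Browning and Sawin \cite{BS} address this question for hypersurfaces by the circle method. Here we degenerate the space of solutions to a space of chains of lines, using concave weights of the kind that Hase-Liu \cite{HL} applies to Jacobian ideals. The principle that lines control curves of higher degree is familiar from work of Harris, Roth and Starr \cite{HRS}. In our case, the theorems of Lefschetz and B\'ezout force the lines through \emph{every} point to behave as expected when $n\geq 3R+2$.

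The paper is organised as follows. We study chains of lines in \S\ref{s:chains} and prove the cohomological estimate in \S\ref{s:coh}. In \S\ref{s:circle} we set up the circle method and treat the major and minor arcs. Theorem \ref{t:main} is deduced in \S\ref{s:main}, and the remaining results in \S\ref{s:rest}. Throughout, $\FF$ is an algebraic closure of $\FF_q$ and
$$
\lambda=n-2R.
$$
Except in the proof of Theorem \ref{t:sharp}, we assume that $\lambda\geq R+2$.

\section{Chains of lines}\label{s:chains}

In this section $\bQ_0$ is a non-singular system of $R$ quadratic forms in $n$ variables over $\FF$, with bilinear map $\bB_0$. Let $X_0\subset\PP^{n-1}$ be its zero locus and let $\widehat X_0\subset\mathbb{A}^n$ be the affine cone. A \emph{chain} is a finite sequence of vectors $\x_i\in\widehat X_0$ such that $\bB_0(\x_{i-1},\x_i)=\0$ for consecutive terms. For $\ba\in\widehat X_0$, let $\Gamma_r(\ba)\subset\mathbb{A}^{nr}$ be the scheme of $(\x_1,\dots,\x_r)$ defined by
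$$
\bQ_0(\x_i)=\bB_0(\x_{i-1},\x_i)=\0,\quad 1\leq i\leq r,
$$
where $\x_0=\ba$. Thus $\Gamma_1(\0)=\widehat X_0$ is integral of dimension $\lambda+R$.

\begin{lemma}\label{l:lines}
If $\ba\neq\0$ then $\Gamma_1(\ba)$ is integral of dimension $\lambda$.
\end{lemma}

\begin{proof}
Since $\bB_0(\ba,\cdot)$ has rank $R$, the projectivisation of $\Gamma_1(\ba)$ is cut out by $R$ quadrics in a projective space of dimension $n-R-1=\dim X_0$. Let $Y$ be an irreducible component, with its reduced structure, and let $c\leq R$ be its codimension in this space. Then $Y$ is also a component of the intersection of $c$ general linear combinations of the quadrics. Hence $\deg Y\leq 2^c$, by B\'ezout's theorem.

On the other hand, $Y$ has codimension $c$ in $X_0$, and $2c\leq 2R<\dim X_0$. The characteristic is odd, so the weak Lefschetz theorem for complete intersections shows that restriction
$$
H^{2c}(\PP^{n-1},\ZZ/2^R\ZZ)\to H^{2c}(X_0,\ZZ/2^R\ZZ)
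$$
is an isomorphism. The class of $Y$ is therefore a multiple of the $c$th power of the hyperplane class. Since $\deg X_0=2^R$, it follows that $2^R\mid\deg Y$.

We conclude that $c=R$ and $\deg Y=2^R$ for every $Y$. Thus $\Gamma_1(\ba)$ is a complete intersection of degree $2^R$ with a single component, which has multiplicity one. A generically reduced complete intersection is reduced, and the lemma follows.
\end{proof}

It will be convenient to put $\phi(\0)=R$, and $\phi(\ba)=0$ for $\ba\neq\0$.

\begin{lemma}\label{l:chains}
For any $\ba\in\widehat X_0$ and $r\geq 1$, the scheme $\Gamma_r(\ba)$ is integral of dimension $\lambda r+\phi(\ba)$.
\end{lemma}

\begin{proof}
We argue by induction, the case $r=1$ being known. Let $d=\dim\Gamma_r(\ba)$. The scheme $\Gamma_{r+1}(\ba)$ is cut out by $2R$ equations in $\Gamma_r(\ba)\times\mathbb{A}^n$, so each component has dimension at least $d+\lambda$. The locus $\x_r=\0$ has codimension at least $\lambda$ in $\Gamma_r(\ba)$. Its preimage has dimension at most $d+R<d+\lambda$, and so contains no component. Elsewhere the fibres are irreducible of dimension $\lambda$. Hence each component dominates $\Gamma_r(\ba)$ and contains the general fibre. There is therefore just one component, and it has dimension $d+\lambda$.

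In particular $\Gamma_{r+1}(\ba)$ is a complete intersection. Choose $\x_i$ successively to be a non-zero smooth point of $\Gamma_1(\x_{i-1})$. At the resulting point the Jacobian matrix of the non-trivial equations is block triangular, with diagonal blocks of full rank. Hence the scheme is generically reduced, and so reduced.
\end{proof}

We call a chain $(\x_1,\x_2,\x_3)$ \emph{regular} if the $3R$ linear forms making up $\bB_0(\x_1,\cdot)$, $\bB_0(\x_2,\cdot)$ and $\bB_0(\x_3,\cdot)$ are linearly independent. This is an open condition.

\begin{lemma}\label{l:regular}
There exists a regular chain.
\end{lemma}

\begin{proof}
The map $\Gamma_3(\0)\to\widehat X_0\times\widehat X_0$ that forgets $\x_2$ is surjective, since one may take $\x_2=\0$. By Lemma \ref{l:chains}, its generic fibre is integral of dimension $n-3R$. This fibre is defined by
\begin{equation}\label{eq:conic}
\bB_0(\x_1,\x_2)=\bQ_0(\x_2)=\bB_0(\x_3,\x_2)=\0,
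\end{equation}
so it is a complete intersection of degree $2^R$ in the variables $\x_2$. Its geometric components are conjugate, and their common multiplicity is a power of the characteristic. This multiplicity divides $2^R$ and so equals $1$. Hence the Jacobian matrix of \eqref{eq:conic} with respect to $\x_2$ has rank $3R$ at a general point of $\Gamma_3(\0)$.
\end{proof}

\begin{lemma}\label{l:irregular}
Let $2f+2\leq u$. Consider the chains $(\x_0,\dots,\x_u)$ for which at least $b$ of the triples $(\x_{2i},\x_{2i+1},\x_{2i+2})$, with $0\leq i\leq f$, are irregular. They form a set of dimension at most $\lambda(u+1)+R-(b-1)/2$.
\end{lemma}

\begin{proof}
We may fix a set $I$ of at least $(b-1)/2$ positive indices of equal parity at which the triples are irregular. Partition $\{0,\dots,u\}$ into the disjoint blocks $\{2i-1,\dots,2i+2\}$, for $i\in I$, together with blocks of length one. We may also prescribe which blocks end in the zero vector.

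Put $\x_{-1}=\0$ and choose the blocks from left to right. Suppose that a block of length $r$ follows the vector $\ba$ and ends in $\ba'$. We claim that the choices for it have dimension at most
$$
\lambda r+\phi(\ba)-\phi(\ba'),
$$
and that the inequality is strict if $r=4$. If $\ba'=\0$, then the dimension is at most $\lambda(r-1)+\phi(\ba)$, which suffices because $\lambda>R$. If $\ba'\neq\0$, the bound is Lemma \ref{l:chains}. It is strict for $r=4$, since the irreducible variety $\Gamma_4(\ba)$ contains $(\0,\y_1,\y_2,\y_3)$ for any regular chain $(\y_1,\y_2,\y_3)$. On summing over the blocks we obtain the bound $\lambda(u+1)+R-\#I$.
\end{proof}

\section{Input from \'etale cohomology}\label{s:coh}

Let $A$ and $V$ be finite dimensional vector spaces over $\FF_q$, viewed as affine spaces. Let $F:V\to A^\vee$ be a non-zero homogeneous quadratic map. For each $m\geq 1$, fix a non-trivial additive character $\psi_m$ of $\FF_{q^m}$. A \emph{cone} will mean a closed subset that contains $0$ and is stable under scaling.

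\begin{proposition}\label{p:coh}
Let $\fM\subset A$ and $\fB\subset F^{-1}(0)$ be cones defined over $\FF_q$. Put
$$
\Sigma=\{(\alpha,x):\alpha\notin\fM,\ x\notin\fB,\ F(x)=0,\ \alpha\circ\mathrm{d}F_x=0\}
$$
and $s=\max\{\dim\Sigma,\ \dim\fM+\dim\fB\}$. Then
$$
\frac{1}{q^{m\dim A}}\sum_{\alpha\in(A\setminus\fM)(\FF_{q^m})}\ \sum_{x\in V(\FF_{q^m})}\psi_m\big(\alpha(F(x))\big)
\ll q^{m(\dim V-\dim A+s+3)/2}+q^{m\dim\fB},
$$
with an implied constant that is independent of $m$.
\end{proposition}

\begin{proof}
The terms with $x\in\fB$ contribute $O(q^{m\dim\fB})$. The terms with $(\alpha,x)\in\Sigma$ are also acceptable, since $2\dim\Sigma\leq\dim A+\dim V+s$.

Let $\Pi=\PP(A)\times\PP(V)$ and $d=\dim\Pi$. The equation $\alpha(F(x))=0$ defines an ample divisor $\cH\subset\Pi$, so its complement $U$ is affine. Let $j:U\to\Pi$ be the inclusion and put $\cK=Rj_*\QQ_\ell$, for a prime $\ell\nmid q$. All cohomology is taken over $\FF$.

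We claim that, for any proper morphism $p:\Pi\to T$ to a variety and any locally closed $Y\subset T$, we have
\begin{equation}\label{eq:artin}
H_c^i(p^{-1}(Y),\cK)=0\quad\text{for $i>d+\dim Y$}.
\end{equation}
By proper base change this group is $H^i_c(Y,R(pj)_*\QQ_\ell)$. The morphism $pj$ is affine. Artin's theorem \cite[Exp.~XIV, Thm.~3.1]{SGA4} therefore shows that the support of $R^b(pj)_*\QQ_\ell$ has dimension at most $d-b$. Hence $H_c^a(Y,R^b(pj)_*\QQ_\ell)$ vanishes unless
$$
a\leq 2\min\{\dim Y,d-b\}\leq\dim Y+d-b,
$$
which proves the claim.

Let $G\subset\Pi$ be the complement of
$$
E=\big(\PP(\fM)\times\PP(V)\big)\cup\big(\PP(A)\times\PP(\fB)\big).
$$
We apply \eqref{eq:artin} to the two pieces of $E$, with $p$ a projection, and to their intersection, with $p$ the identity. The Mayer--Vietoris sequence gives $H^i(E,\cK)=0$ for $i>d+s+1$. Taking $T$ to be a point gives $H^i(\Pi,\cK)=0$ for $i>d$. By excision, $H_c^i(G,\cK)=0$ for $i>d+s+2$.

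The singular locus of the scheme $\cH\cap G$ is the image of $\Sigma$. Let $G'$ be its complement in $G$. Applying \eqref{eq:artin} to this locus, with $p$ the identity, and using excision again, we find that
\begin{equation}\label{eq:vanish}
H_c^i(G',\cK)=0\quad\text{for $i>d+s+2$}.
\end{equation}

The divisor $\cH\cap G'$ is smooth. By purity, the only cohomology sheaves of $\cK$ on $G'$ are $\QQ_\ell$ in degree $0$, and the sheaf $\QQ_\ell(-1)$ on $\cH\cap G'$ in degree $1$. Thus the trace function of $\cK$ on $G'(\FF_{q^m})$ is $1-q^m1_{\cH}$. Moreover, Deligne's theorem \cite[Thm.~3.3.1]{deligne} shows that the eigenvalues of Frobenius on $H_c^i(G',\cK)$ have modulus at most $q^{(i+1)/2}$. The trace formula and \eqref{eq:vanish} now yield
$$
\sum_{G'(\FF_{q^m})}(q^m1_{\cH}-1)\ll q^{m(d+s+3)/2}.
$$
Finally, the pairs $(\alpha,x)$ above a given point of $G'(\FF_{q^m})$ contribute $(q^m-1)(q^m1_{\cH}-1)$ to the double sum. The proposition follows, since $d=\dim A+\dim V-2$.
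\end{proof}

We have no useful control over the implied constant here. It will be removed by the following device. We say that a sequence $(E_m)_{m\geq 1}$ has \emph{length at most $L$} if there are signs and complex numbers $\gamma_i$, independent of $m$, such that $E_m=\sum_{i\leq L}\pm\gamma_i^m$.

\begin{lemma}\label{l:length}
The following statements hold.
\begin{enumerate}
\item[(i)] If $(E_m)$ has length at most $L$ and $E_m=O(T^m)$ as $m\to\infty$, then $|E_1|\leq LT$.
\item[(ii)] If $Y\subset\mathbb{A}^a$ is defined over $\FF_q$ by $b$ equations of degree at most $2$, then the sequence $\#Y(\FF_{q^m})$ has length at most $17^{a+b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), first cancel equal terms of opposite sign. Each remaining $\gamma_i\neq 0$ gives a pole of $\sum_m E_mz^m$ at $z=1/\gamma_i$, whence $|\gamma_i|\leq T$. Part (ii) is the case $d=2$ of Bombieri's bound $(4d+9)^{a+b}$ for the total degree of the zeta function of a variety defined by equations of degree at most $d$ (see \cite{bombieri}).
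\end{proof}

\section{Setting up the circle method}\label{s:circle}

\subsection{Preliminaries}

The formula in Theorem \ref{t:main} is linear in each $W_v$. It is also compatible with replacing $W(\x)$ by $W(\x/a)$ and $P$ by $P/a$, for a fixed id\`ele $a$. We may therefore assume that $W_v$ is the indicator function of
$$
\Omega_v=\bb_v+\pi_v^{J_v}\cO_v^n\subset\cO_v^n,
$$
where $J=\sum_v J_vv$ is an effective divisor. We write $L(E)$ for the Riemann--Roch space of a divisor $E$, and $\ell(E)$ for its dimension. Fix an effective divisor $H$ such that the coefficients of $\bQ$ lie in $L(H)$. Put
$$
D=-\sum_v\ord_v(P_v)v,\qquad e=\deg D,
$$
so that $|P|=q^e$. Unless otherwise indicated, implied constants depend only on $K$, $\bQ$ and $W$. We suppose that $e$ is large in terms of these data. (For bounded $e$ the theorem is trivial, once the product of local densities has been bounded in \S\ref{s:series}.)

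We may assume that $\bN\in L(2D+H)^R$, since otherwise both $N_W(\bQ,\bN;P)$ and one of the local densities vanish. By Riemann--Roch, the set of $\x\in K^n$ with $W(\x/P)=1$ is a coset
$$
\cC=\bb+V_0\subset L(D)^n,\quad\text{where}\quad V_0=L(D-J)^n.
$$
Let $A$ be the dual of $L(2D+H)^R$, and put
\begin{equation}\label{eq:theta}
\theta=\dim V_0-\dim A=\lambda e+(n-R)(1-g)-n\deg J-R\deg H.
\end{equation}

We shall work over all the constant field extensions $K_m=K\FF_{q^m}$ at once. Let $N_m$ be the number of $\x\in\cC(\FF_{q^m})$ with $\bQ(\x)=\bN$, so that $N_1=N_W(\bQ,\bN;P)$. By orthogonality,
\begin{equation}\label{eq:circle}
N_m=q^{m\theta}\sum_{\alpha\in A(\FF_{q^m})}S_m(\alpha),\qquad
S_m(\alpha)=\frac{1}{q^{m\dim V_0}}\sum_{\x\in\cC(\FF_{q^m})}\psi_m\big(\alpha(\bQ(\x)-\bN)\big).
\end{equation}

Our major arcs are described by divisors, as in \cite{sawin,HL}. For an effective divisor $Z$ on $C_\FF$ with $\deg Z\leq e/2$, let $A_Z\subset A$ be the annihilator of $L(2D+H-Z)^R$. Riemann--Roch shows that $\dim A_Z=R\deg Z$ and $A_Z\cap A_{Z'}=A_{\min(Z,Z')}$. Thus, if $\alpha$ lies in some $A_Z$, there is a least such $Z$. We call it the \emph{denominator} of $\alpha$. By uniqueness, it is defined over $\FF_{q^m}$ whenever $\alpha$ is.

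The spaces $A_Z$ with $\deg Z=j$ form a vector bundle over the $j$th symmetric power of $C$. Their union $\fM_j$ is therefore a cone defined over $\FF_q$, with
\begin{equation}\label{eq:dimM}
\dim\fM_j\leq(R+1)j.
\end{equation}
It consists of the $\alpha$ whose denominator has degree at most $j$. We take the major arcs to be
$$
\fM=\fM_k,\quad\text{where}\quad k=\left\lfloor\frac{e}{18R(R+2)}\right\rfloor.
$$

The places of bad reduction are controlled by the next result. An integral vector is \emph{primitive} if one of its coordinates is a unit.

\begin{lemma}\label{l:minors}
There is an effective divisor $\Theta$ on $C$ such that the following hold at every place $v$ of every constant field extension of $K$.
\begin{enumerate}
\item[(i)] If $\x\in\cO_v^n$ is primitive and $\bQ(\x)=\0$, then some $R\times R$ minor of $\pi_v^{H_v}\bB(\x,\cdot)$ has order at most $\Theta_v$.
\item[(ii)] If $\bc\in\cO_v^R$ is primitive, then the matrix of $\pi_v^{H_v}\bc.\bQ$ has a minor of size $n-R+1$ whose order is at most $\Theta_v$.
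\end{enumerate}
\end{lemma}

\begin{proof}
Over $\overline K$, the forms $Q_i$ and the maximal minors of $\bB(\x,\cdot)$ have no common non-trivial zero. The same is true of the minors of size $n-R+1$ of $\bc.\bQ$, as forms in $\bc$. Indeed, suppose that $\bc\neq\0$ and that the radical of $\bc.\bQ$ has dimension at least $R$. The system imposes at most $R-1$ equations on this radical, which must then contain a singular point of $X$.

In either case, the Nullstellensatz expresses a power of each coordinate as a combination of the relevant forms, whose coefficients are fixed polynomials over $K$. It suffices to take $\Theta=nH+\Theta'$, where $\Theta'$ bounds the poles of the coefficients of these polynomials.
\end{proof}

\subsection{The singular series}\label{s:series}

For a place $v$ of $K_m$, let $\Omega_v$ be the ball with the same centre and exponent as at the place of $K$ below it. Put $\bt_v=\bN/P_v^2$ and
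$$
\rho_v(j)=q_v^{Rj+nJ_v}\vol\{\x\in\Omega_v:\ord_v(\bQ(\x)-\bt_v)\geq j-H_v\},
$$
so that $\rho_v(0)=1$. Let $a_v(0)=1$ and $a_v(j)=\rho_v(j)-\rho_v(j-1)$ for $j\geq 1$. For an effective divisor $Z$ of $K_m$, we write $\rho_m(Z)=\prod_v\rho_v(Z_v)$ and $a_m(Z)=\prod_v a_v(Z_v)$. Then $\rho_m(Z)=\sum_{0\leq Z'\leq Z}a_m(Z')$.

Suppose that $\deg Z\leq k$. By Riemann--Roch, the vectors $\x/P$ with $\x\in\cC(\FF_{q^m})$ are equidistributed modulo $Z$ in $\prod_v\Omega_v$. Hence
\begin{equation}\label{eq:rho}
\sum_{\alpha\in A_Z(\FF_{q^m})}S_m(\alpha)
=\frac{\#\{\x\in\cC(\FF_{q^m}):\bQ(\x)-\bN\in L(2D+H-Z)^R\}}{q^{m(\dim V_0-R\deg Z)}}=\rho_m(Z).
\end{equation}
M\"obius inversion now gives
\begin{equation}\label{eq:major}
\sum_{\alpha\in\fM(\FF_{q^m})}S_m(\alpha)=\sum_{\deg Z\leq k}a_m(Z).
\end{equation}

\begin{lemma}\label{l:series}
There is a constant $c=O(1)$ such that, for all $m\geq 1$,
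$$
\sum_{Z\geq 0}|a_m(Z)|\,q^{2m\deg Z/5}\ll q^{mc}.
$$
\end{lemma}

\begin{proof}
Let $\psi_v$ be an additive character with conductor $\cO_v$. For $j\geq 1$ we have
$$
a_v(j)=\sum_{\substack{\bc\bmod{\pi_v^j}\\ \text{primitive}}}\int_{\cO_v^n}\psi_v\Big(\pi_v^{H_v-j}\,\bc.\big(\bQ(\bb_v+\pi_v^{J_v}\y)-\bt_v\big)\Big)\mathrm{d}\y.
$$
Let $\mathbf{M}$ be the matrix of $\pi_v^{H_v+2J_v}\bc.\bQ$. By squaring and differencing, the squared modulus of the integral is at most the measure of the set of $\y\in\cO_v^n$ with $\mathbf{M}\y\equiv\0\bmod{\pi_v^j}$. Lemma \ref{l:minors}(ii) and the Smith normal form bound this measure by $q_v^{2c_v-(n-R+1)j}$, where $c_v=\Theta_v/2+nJ_v$. Since $n\geq 3R+2$, we obtain
$$
|a_v(j)|\leq q_v^{c_v-(n-3R+1)j/2}\leq q_v^{c_v-3j/2}.
$$
The sum in the lemma is therefore at most $q^{mc}\zeta_{K_m}(11/10)$, with $c=\frac12\deg\Theta+n\deg J$. The zeta value is bounded in terms of $g$.
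\end{proof}

It follows that the local densities exist and that their product converges absolutely. Moreover, $\rho_v(j)\to q_v^{RH_v+nJ_v}\sigma_v(\bt_v)$ as $j\to\infty$, so \eqref{eq:theta} gives
\begin{equation}\label{eq:mainterm}
q^\theta\sum_{Z\geq 0}a_1(Z)=q^{(1-g)(n-R)}|P|^\lambda\prod_v\sigma_v(\bN/P_v^2).
\end{equation}

\subsection{Exceptional solutions}

In this subsection we work over $\FF$. For a divisor $E$, let
$$
M(E)=\{\x\in L(E)^n:\bQ(\x)=\0\}.
$$
Choose a divisor $D'$ defined over $\FF_q$ with $\deg D'=e/2+O(1)$. For $\x\in L(D)^n$ we put
$$
\tau(\x)=\dim\{\y\in L(D')^n:\bB(\x,\y)=\0\}.
$$
A count of equations suggests that $\tau(\x)$ is close to $(n-3R)e/2$. We call $\x$ \emph{exceptional} if
$$
\tau(\x)\geq\frac{(n-3R)e}{2}+\frac e3.
$$
The exceptional vectors form a cone defined over $\FF_q$. Let $\fB_0$ be its intersection with $M(D)$.

\begin{lemma}\label{l:degen}
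We have $\dim M(E)\leq\lambda\deg E+O(1)$ for every divisor $E$ of non-negative degree. Furthermore,
$$
\dim\fB_0\leq\lambda e-\frac{e}{18R}+O(1).
$$
\end{lemma}

\begin{proof}
Fix a point $p\in C(\FF)$ outside the support of $H$ at which the reduction $\bQ_0$ of $\bQ$ is non-singular. Let $t$ be a uniformiser at $p$. We may assume that $u=\deg E-2g\geq 0$. By Riemann--Roch there are $s_0,\dots,s_u\in L(E)$ with $t^{E_p}s_i=t^i+O(t^{i+1})$, and they span a subspace of codimension $g$.

Define weights by $w_0=0$ and $w_i-w_{i-1}=2(u+1-i)$, for $1\leq i\leq u$. For $\ve\in\FF^*$ and $\x_i\in\FF^n$, we substitute
\begin{equation}\label{eq:subst}
\x=\sum_{i=0}^u\ve^{-w_i}s_i\x_i.
\end{equation}
The coefficient of $t^l$ in $t^{2E_p}\bQ(\x)$ is a sum of terms that are bilinear in $(\x_i,\x_j)$, with $i+j\leq l$, each multiplied by $\ve^{-w_i-w_j}$. When $i+j=l$ the bilinear term is $\bB_0(\x_i,\x_j)$. The weights are strictly increasing and strictly concave. Hence, for $l\leq 2u$, the sum $w_i+w_j$ is largest precisely when $i+j=l$ and $|i-j|\leq 1$. After multiplying by the appropriate power of $\ve$, each of these coefficients becomes a polynomial in $\ve$. Its value at $\ve=0$ is $\bQ_0(\x_i)$ if $l=2i$, and $2\bB_0(\x_i,\x_{i+1})$ if $l=2i+1$.

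Let $Y\subset M(E)$ be a cone. Take the closure of the set of $(\ve,\x_0,\dots,\x_u)$ for which $\ve\neq 0$ and \eqref{eq:subst} lies in $Y$, and let $Y_0$ be its fibre over $\ve=0$. Every component of the closure contains the line on which all the $\x_i$ vanish. The principal ideal theorem therefore gives
$$
\dim Y_0\geq\dim Y-ng.
$$
We have just seen that $Y_0$ consists of chains. Thus $Y_0\subset\Gamma_{u+1}(\0)$, and the first assertion follows from Lemma \ref{l:chains}.

Now take $E=D$ and $Y=\fB_0$. Let
$$
f=\min\{\deg D'-2g,\ \lfloor u/2\rfloor-1\}=e/2+O(1),
$$
and choose $s'_0,\dots,s'_f\in L(D')$ with $t^{D'_p}s'_j=t^j+O(t^{j+1})$. These span a subspace of codimension $O(1)$. Put $w'_0=0$ and $w'_j-w'_{j-1}=2u+1-4j$, for $1\leq j\leq f$, and substitute
$$
\y=\sum_{j=0}^f\ve^{-w'_j}s'_j\y_j.
$$
The increments of $w$ and $w'$ are distinct positive integers, and the $j$th increment of $w'$ lies strictly between the $2j$th and $(2j+1)$st increments of $w$. Suppose that $l=3j+r$, with $0\leq j\leq f$ and $0\leq r\leq 2$. The $l$ largest increments then consist of $2j+r$ from $w$ and $j$ from $w'$. Hence the maximum of $w_a+w'_b$ over $a+b\leq l$ is attained only at $(a,b)=(2j+r,j)$.

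We normalise the coefficients of $1,t,\dots,t^{3f+2}$ in $t^{D_p+D'_p}\bB(\x,\y)$ as before. This gives a system of linear equations in $(\y_0,\dots,\y_f)$, depending polynomially on $(\ve,\x_0,\dots,\x_u)$. At $\ve=0$ it reads
\begin{equation}\label{eq:limit}
\bB_0(\x_{2j},\y_j)=\bB_0(\x_{2j+1},\y_j)=\bB_0(\x_{2j+2},\y_j)=\0,\quad 0\leq j\leq f.
\end{equation}
If $\ve\neq 0$ and $\x$ is exceptional, the solution space has dimension at least $(n-3R)e/2+e/3-O(1)$. By semicontinuity, the same is true at every point of $Y_0$. On the other hand, if exactly $b$ of the triples in \eqref{eq:limit} are irregular, the solution space has dimension at most $(n-3R)(f+1)+3Rb$. Hence $b\geq e/(9R)-O(1)$ throughout $Y_0$, and Lemma \ref{l:irregular} completes the proof.
\end{proof}

\subsection{The critical locus}

We continue to work over $\FF$, and study the condition
\begin{equation}\label{eq:crit}
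\alpha(\bB(\x,\y))=0\quad\text{for all $\y\in V_0$}.
\end{equation}

\begin{lemma}\label{l:denominator}
Suppose that $\x\in L(D)^n$ is not exceptional and that \eqref{eq:crit} holds. Then $\alpha$ has a denominator of degree at most $e/2$.
\end{lemma}

\begin{proof}
View $\bB(\x,\cdot)$ as a map of sheaves $\cO_C^n\to\cO_C(D+H)^R$, with kernel $\mathscr{T}$ and image $\mathscr{I}$. Let $R'$ be the rank of $\mathscr{I}$. Since $\mathscr{I}$ embeds in $\cO_C(D+H)^{R'}$, we have $\deg\mathscr{I}=R'(e+\deg H)-l$ for some $l\geq 0$. Riemann--Roch gives
$$
\tau(\x)=h^0(\mathscr{T}(D'))=\frac{(n-3R')e}{2}+l+h^1(\mathscr{T}(D'))+O(1).
$$
As $\x$ is not exceptional, it follows that $R'=R$ and
\begin{equation}\label{eq:small}
l+h^1(\mathscr{T}(D'))\leq e/3+O(1).
\end{equation}

We claim that $H^1(\mathscr{T}(D-J))=0$. Otherwise, Serre duality provides a non-zero map $\mathscr{T}(D-J)\to\omega_C$. Composing it with multiplication by elements of $L(D-J-D')$, we find that
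$$
h^1(\mathscr{T}(D'))\geq\ell(D-J-D')=e/2+O(1),
$$
contrary to \eqref{eq:small}.

Hence $\bB(\x,\cdot)$ maps $V_0$ onto $H^0(\mathscr{I}(D-J))$. The quotient $\cO_C(D+H)^R/\mathscr{I}$ has length $l$, so $\mathscr{I}\supset\cO_C(D+H-G)^R$ for an effective divisor $G$ of degree $l$. Thus $\alpha$ annihilates $L(2D+H-G-J)^R$. Finally, $\deg(G+J)\leq e/2$ by \eqref{eq:small}.
\end{proof}

\begin{lemma}\label{l:fibre}
Suppose that $\alpha$ has denominator $Z$, with $\deg Z\leq e/2$. Then the $\x\in M(D)$ satisfying \eqref{eq:crit} form a set of dimension at most $\lambda(e-\deg Z)+O(1)$.
\end{lemma}

\begin{proof}
Let $\x\neq\0$ be such a vector, and let $G$ be the largest effective divisor with $\x\in L(D-G)^n$. By Lemma \ref{l:minors}(i) and Cramer's rule, the image sheaf of $\bB(\x,\cdot)$ contains $\cO_C(D+H-G-\Theta)^R$. Put $Z'=\min(Z,G+\Theta+J)$. By Riemann--Roch, $V_0$ surjects onto the space of sections of $\cO_C(D-J)^n$ over the subscheme $Z$. Hence
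$$
L(2D+H-Z')^R\subset\bB(\x,V_0)+L(2D+H-Z)^R.
$$
It follows that $\alpha\in A_{Z'}$, and the minimality of $Z$ forces $Z\leq G+\Theta+J$. Thus $\x\in M(D-Z+\Theta+J)$, and we conclude by Lemma \ref{l:degen}.
\end{proof}

\subsection{Contribution from the minor arcs}

We write $O_*$ for an estimate whose implied constant is independent of $m$, but may depend on everything else.

\begin{lemma}\label{l:minor}
There is a constant $\kappa$, depending only on $K$, $\bQ$ and $W$, such that
$$
N_m=q^{m\theta}\sum_{\deg Z\leq k}a_m(Z)+O_*\big(q^{m(\lambda e-k/2+\kappa)}\big).
$$
\end{lemma}

\begin{proof}
By \eqref{eq:circle} and \eqref{eq:major}, we must estimate the contribution from $\alpha\notin\fM$. We homogenise, by putting $V=V_0\oplus\FF_q$ and
$$
F(\y,z)=\bQ(\y+z\bb)-z^2\bN.
$$
Let $\fB$ be the cone of zeros of $F$ for which $\y+z\bb$ is exceptional. Its intersection with the hyperplane $z=0$ lies in $\fB_0$, so that $\dim\fB\leq\dim\fB_0+1$. Lemma \ref{l:degen} and \eqref{eq:dimM} give
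\begin{equation}\label{eq:corner}
\dim\fM+\dim\fB\leq(R+1)k+\lambda e-(R+2)k+O(1)=\lambda e-k+O(1).
\end{equation}

Let $\Sigma'$ be the set of $(\alpha,\y,z)$ such that $\alpha\notin\fM$, $(\y,z)\notin\fB$, $F(\y,z)=0$, and \eqref{eq:crit} holds for $\x=\y+z\bb$. By Lemma \ref{l:denominator}, any such $\alpha$ has a denominator of degree $j$, with $k<j\leq e/2$. For fixed $\alpha$, the last two conditions define a cone in $V$. By Lemma \ref{l:fibre}, its intersection with $z=0$ has dimension at most $\lambda(e-j)+O(1)$, and so the same is true of the cone. Since $\lambda\geq R+2$, we deduce from \eqref{eq:dimM} that
\begin{equation}\label{eq:sigma}
\dim\Sigma'\leq\max_{k<j\leq e/2}\{(R+1)j+\lambda(e-j)\}+O(1)\leq\lambda e-k+O(1).
\end{equation}

We apply Proposition \ref{p:coh} to $F$ and $\fB$, and also to their restrictions to $V_0$. Both quadratic maps are non-zero, by Lemma \ref{l:degen}. In both cases $\Sigma\subset\Sigma'$, so \eqref{eq:corner} and \eqref{eq:sigma} give $s\leq\lambda e-k+O(1)$. In view of \eqref{eq:theta}, both normalised sums are $O_*(q^{m(\lambda e-k/2+\kappa)})$, for a suitable $\kappa=O(1)$.

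Their difference is the part of the sum over $V$ in which $z\neq 0$. The substitution $(\alpha,\y)\mapsto(z^{-2}\alpha,z\y)$ shows that each $z\neq 0$ contributes the same amount as $z=1$. The difference is therefore $q^m-1$ times the contribution from $\alpha\notin\fM$ to \eqref{eq:circle}, and the lemma follows.
\end{proof}

\section{Fixing the constant field: proof of Theorem \ref{t:main}}\label{s:main}

In order to pass from Lemma \ref{l:minor} to a uniform estimate at $m=1$, we approximate the singular series by a sequence of controlled length.

A curve over a finite field has divisors of every degree. For $j\in\{k-1,k\}$, choose a divisor $E_j$ of degree $j$ over $\FF_q$, and consider the variety
$$
Y_j=\left\{(f,\x,\y)\in L(E_j)\times\cC\times L(2D+H-E_j)^R: f\neq 0,\ \bQ(\x)-\bN=f\y\right\}.
$$
Exactly $q^{m\ell(E_j-Z)}-1$ non-zero functions $f$ over $\FF_{q^m}$ satisfy $(f)+E_j\geq Z$. Hence \eqref{eq:rho} gives
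$$
q^{m(Rj-\dim V_0)}\#Y_j(\FF_{q^m})=\sum_{f\neq 0}\rho_m\big((f)+E_j\big)=\sum_{Z\geq 0}a_m(Z)\big(q^{m\ell(E_j-Z)}-1\big).
$$
Denote this quantity by $T_{j,m}$, and put
$$
\fS_m=\frac{T_{k,m}-q^mT_{k-1,m}}{q^m-1}.
$$
By Riemann--Roch, the coefficient of $a_m(Z)$ in $\fS_m$ is $1$ if $\deg Z\leq k-2g$. It vanishes if $\deg Z>k$, and it has modulus at most $q^{m(2g+1)}$ in the remaining range. Lemma \ref{l:series} therefore shows that $\fS_m$ differs from each of
\begin{equation}\label{eq:two}
\sum_{\deg Z\leq k}a_m(Z)\quad\text{and}\quad\sum_{Z\geq 0}a_m(Z)
\end{equation}
by $O(q^{m(\kappa'-2k/5)})$, where $\kappa'=O(1)$. On combining the first comparison with Lemma \ref{l:minor}, we obtain
\begin{equation}\label{eq:Em}
\mathscr{E}_m:=(q^m-1)(N_m-q^{m\theta}\fS_m)=O_*\big(q^{m(\lambda e-2k/5+\kappa'')}\big),
\end{equation}
where $\kappa''$ depends only on $K$, $\bQ$ and $W$.

Now $N_m$ counts the points of an affine variety defined by equations of degree at most $2$. On subtracting the locus $f=0$, we see that $\#Y_j(\FF_{q^m})$ is a difference of two such counts. In each case the number of variables and the number of equations add up to at most $(n+4R+1)e+O(1)$. By Lemma \ref{l:length}(ii), the sequence $(\mathscr{E}_m)$ has length $O(17^{(n+4R+1)e})$. Lemma \ref{l:length}(i) and \eqref{eq:Em} yield
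$$
N_1-q^\theta\fS_1\ll 17^{(n+4R+1)e}q^{\lambda e-2k/5},
$$
where the implied constant no longer depends on $P$ or $\bN$.

Since $n\geq 3R+2$, we have $R(R+2)\leq n^2/8$ and $n+4R+1\leq 7n/3$. Hence
$$
90R(R+2)(n+4R+1)\leq 27n^3,
$$
and our hypothesis on $q$ gives $17^{(n+4R+1)e}\leq q^{\Delta e}$. Moreover, $2k/5=2\Delta e+O(1)$. Using the second comparison in \eqref{eq:two}, we conclude that
$$
N_1=q^\theta\sum_{Z\geq 0}a_1(Z)+O(q^{(\lambda-\Delta)e}).
$$
In view of \eqref{eq:mainterm}, this proves Theorem \ref{t:main}.

\section{Consequences and optimality}\label{s:rest}

By the implicit function theorem, $\sigma_v(\bt)>0$ if $W_v$ is the indicator function of a compact open set containing a non-singular solution of $\bQ(\x)=\bt$. If this holds at every place, then the product of the local densities is positive, since it converges absolutely.

\begin{proof}[Proof of Corollary \ref{c:hom}]
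Suppose that $X$ has points everywhere locally. At finitely many places, let $W_v$ be the indicator function of a small ball about a vector representing a prescribed point of $X(K_v)$. Elsewhere use the indicator function of $\cO_v^n$. Then $\prod_v\sigma_v(\0)>0$, so $N_W(\bQ,\0;P)\to\infty$ as $|P|\to\infty$. Since $\x$ and $\x/P_v$ define the same projective point, the Hasse principle and weak approximation follow.

A point of height $q^e$ corresponds to a divisor class $[D]$ of degree $e$, together with a base point free element of $M(D)(\FF_q)$, taken up to scalars. By M\"obius inversion, the number of such points is
$$
\frac{1}{q-1}\sum_{[D]}\ \sum_{\substack{G\geq 0\\ \deg G\leq e}}\mu(G)\big(\#M(D-G)(\FF_q)-1\big).
$$
There are $h_K$ classes $[D]$. We insert Theorem \ref{t:main} and use $\sum_G\mu(G)q^{-\lambda\deg G}=1/\zeta_K(\lambda)$. The error terms can be summed, and the tail of this series is negligible, because $\lambda-\Delta>1$.
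\end{proof}

\begin{proof}[Proof of Corollary \ref{c:inhom}]
For $v\neq v_0$, take $P_v=1$ and let $W_v$ be the indicator function of $\Omega_v$. Let $W_{v_0}$ be the indicator function of a ball about a non-trivial zero of $\bQ$, small enough for $\bQ$ to be a submersion on it. Then $\sigma_{v_0}(\bt)$ is a positive constant for $\bt$ near $\0$. As $|P_{v_0}|_{v_0}\to\infty$, the product in Theorem \ref{t:main} is therefore eventually a positive constant, and the number of solutions tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Here $1\leq\lambda\leq R+1$. Let $\Lambda\subset K^n$ be a subspace of dimension $\lambda$, and consider the vector space of systems $\bQ$ that vanish on $\Lambda$. We claim that its general member is non-singular.

If $\x\notin\Lambda$, the gradients $\nabla Q_i(\x)$ can be prescribed arbitrarily. Having a singular zero at $\x$ is then a condition of codimension $R+(n-R)>\dim\PP^{n-1}$. If $\0\neq\x\in\Lambda$, the gradients are $R$ arbitrary linear forms on the quotient by $\Lambda$, which has dimension $2R$. Their dependence is a condition of codimension $R+1>\dim\PP(\Lambda)$. This proves the claim. Since $K$ is infinite, we may choose such a system $\bQ$ over $K$.

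Fix a place $v_0$ and a non-zero $\bb\in\Lambda$. Let $W_{v_0}$ be the indicator function of $\bb+\pi_{v_0}^j\cO_{v_0}^n$, and let $W_v$ be that of $\cO_v^n$ for $v\neq v_0$. Then $\sigma_{v_0}(\0)\ll q_{v_0}^{-j(n-R)}$, and the other densities do not depend on $j$. The asymptotic formula would therefore imply that
$$
\limsup_{|P|\to\infty}|P|^{-\lambda}N_W(\bQ,\0;P)\ll q_{v_0}^{-j(n-R)}.
$$
On the other hand, Riemann--Roch shows that the vectors in $\Lambda$ alone contribute $\gg q_{v_0}^{-j\lambda}$ to the left hand side. Both implied constants are independent of $j$. Since $\lambda<n-R$, we obtain a contradiction when $j$ is large.
\end{proof}

\end{document}
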